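\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sfF}{\mathsf{F}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Pp}{\mathsf{P}}
\newcommand{\scrN}{\mathscr{N}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calC}{\mathcal{C}}
\renewcommand{\d}{\mathsf{d}}
\newcommand{\pa}{\partial}

\title[Overdamped limit beyond blow-up]{Overdamped limit for the gravitational Vlasov--Poisson--Fokker--Planck equation beyond the Keller--Segel blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

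\begin{document}

\begin{abstract}
We prove the overdamped limit of the planar gravitational Vlasov--Poisson--Fokker--Planck equation for all times and arbitrary mass, for rotation-invariant data. Above the critical mass, the limiting Keller--Segel equation blows up while the kinetic solutions stay smooth. We show that the spatial densities converge, in the $2$-Wasserstein distance and locally uniformly in time, to a unique continuation that carries a growing point mass. We also resolve this point mass. At friction $\gamma$, it is a core of radius $\exp(-\gamma^2(S(t)+o(1)))$, whose mass profile on the logarithmic scale is the explicit solution of a Hamilton--Jacobi equation. Velocities in the core are Maxwellian, at a temperature set by the enclosed mass and not by the heat bath. The proof rests on an exact balance between the energy released by the collapse and the growth of the phase-space density.
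\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the kinetic Vlasov--Fokker--Planck equation
\begin{equation}\label{eq:kinetic}
\pa_t\mu_t^\gamma+\gamma\,v\cdot\nabla_x\mu_t^\gamma+\gamma\nabla_v\cdot\bigl(\mu_t^\gamma(\sfF(x,\rho_t^\gamma)-\gamma v)\bigr)=\gamma^2\Delta_v\mu_t^\gamma\,,\qquad (x,v)\in\R^2\times\R^2\,,
\end{equation}
for a probability density $\mu_t^\gamma$ with $x$-marginal $\rho_t^\gamma$. The parameter $\gamma\ge1$ measures the friction, and the force is the attractive Newtonian one,
\[
\sfF(\cdot,\rho)=-\nabla K\star\rho\,,\qquad K(x)=\chi\log|x|\,,\qquad\chi>0\,.
\]
As $\gamma\to\infty$, one expects $\rho^\gamma$ to approach a solution of the Keller--Segel equation
\begin{equation}\label{eq:KS}
\pa_t\rho_t+\nabla_x\cdot\bigl(\rho_t\,\sfF(\cdot,\rho_t)\bigr)=\Delta_x\rho_t\,,\qquad x\in\R^2\,.
\end{equation}
In the usual normalization of \eqref{eq:KS} the total mass is $2\pi\chi$, so the critical mass $8\pi$ corresponds to $\chi=4$.

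For $\chi>4$ the two equations behave differently. Solutions of \eqref{eq:kinetic} are global and smooth \cite{Deg86,VO90}, whereas solutions of \eqref{eq:KS} with finite second moment blow up in finite time \cite{BDP06,JL92}. In this paper we determine what the kinetic solutions converge to after that time, under rotational symmetry.

\subsubsection*{Formal derivation of the post-collapse dynamics}
The usual derivation of \eqref{eq:KS} assumes that $\mu_t^\gamma$ is close to $\rho_t^\gamma$ times the Maxwellian of temperature one. This cannot persist after blow-up. Consider a core of mass $m$, temperature $\theta$ and radius $e^{-\gamma^2s}$. The virial theorem forces $\theta=\chi m/4$. The potential energy of the core is about $-\frac\chi2m^2\gamma^2s$, and the core loses energy to the bath at the rate $2\gamma^2m(\theta-1)$. At fixed $m$ this suggests
\[
\frac{ds}{dt}=1-\frac{m_*}{m}\,,\qquad m_*:=\frac4\chi\,.
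\]
Thus a core heavier than $m_*$ should be hotter than the bath and should contract exponentially fast.

This computation assumes that the released energy stays in the core until friction removes it. That energy is of order $\gamma^2$ per unit time, and a particle of speed $\gamma$ travels a distance of order one before friction stops it. So there is exactly enough energy to eject a macroscopic amount of mass, which would change the limiting equation. Excluding such an ejection is the main difficulty.

\subsubsection*{Novelty of the current work}
Poupaud and Soler \cite{PS00} proved the overdamped limit for the Vlasov--Poisson--Fokker--Planck system for short times. In the plane, Goudon \cite{Gou05} obtained it globally in time for repulsive forces, and for attractive forces under a smallness condition that prevents concentration. Higher dimensions and rates were studied in \cite{Bla23,EM10,HR18}. Choi and Tse \cite{CT22}, whose work is our point of departure, proved the rate $1/\gamma$ in the $2$-Wasserstein distance for a large class of singular forces, including Newtonian attraction. Their result holds on a time interval on which the kinetic solutions have $\gamma$-independent Sobolev bounds. As far as we know, no earlier convergence result for \eqref{eq:kinetic} goes past the blow-up time of \eqref{eq:KS}.

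The blow-up itself is by now well understood in the radial case \cite{BC26,HV96}. Continuations have been constructed from parabolic regularizations \cite{DS09,LSV12,Pou02,Vel04}, and in general they depend on the regularization \cite{DS09,LSV12}. Radial continuations through the cumulated mass were studied in \cite{Bil08,PZ04}; see also \cite{BKLN06}. In the physics literature, the growth of a Dirac peak is described in \cite{CM10,SC04}, and the virial theorem for the inertial model is derived in \cite{CS06}. We do not claim the radial continuation of \eqref{eq:KS} as new. What is new is that the kinetic equation selects it, and the description of the singularity that the kinetic equation provides.

\subsubsection*{Notation}
We identify absolutely continuous measures with their densities. We write $\E_t$ for integration against $\mu_t^\gamma$, and $\Pp_t(A)=\mu_t^\gamma(A)$. The centered Gaussian measure on $\R^2$ with covariance $\theta I$ is $\scrN_\theta$, the ball of radius $r$ around the origin is $B_r$, and $\d_2$ is the $2$-Wasserstein distance. We set
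\[
q(m):=m(m-m_*)\,.
\]

\subsubsection*{Outline of methodology}
We attach to each point $(x,v)$ a \emph{spatial depth} and a \emph{phase-space depth},
\begin{equation}\label{eq:depths}
\sigma:=\frac1{\gamma^2}\log\frac1{|x|}\,,\qquad a:=\frac1{2\gamma^2}\log\mu_t^\gamma(x,v)\,.
\end{equation}
The potential energy is a functional of the law of $\sigma$. The law of $a$ is invariant under the Hamiltonian part of \eqref{eq:kinetic}, however violent that part is. The proof has three steps.
\begin{enumerate}[label=(\roman*)]
\item A dispersive estimate shows that $\sigma-a\to0$ in measure.
\item The speed at which $a$ grows is limited by the Fisher information in velocity. The Cram\'er--Rao inequality and a virial identity at each depth turn this into an upper bound on the released energy. This bound equals the energy that friction removes inside the core. Hence no energy is left for ejection, and all the inequalities used are equalities.
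\item The equality cases identify the velocity distribution and give the boundary condition at $x=0$ that makes the limit unique.
\end{enumerate}

\subsection{Main assumption and results}
We assume the following on the initial data.
\begin{enumerate}
\item[(\textbf{A})] Each $\mu_0^\gamma$ is a probability density in the Schwartz class $\mathcal S(\R^4)$, with $\mu_0^\gamma(Ox,Ov)=\mu_0^\gamma(x,v)$ for all $O\in SO(2)$. Moreover,
\[
\sup_{\gamma\ge1}\Bigl\{\|\mu_0^\gamma\|_{L^\infty}+\E_0|v|^2+\E_0|x|^2\Bigr\}<\infty\,,\qquad\lim_{\gamma\to\infty}\d_2(\rho_0^\gamma,\rho_0)=0
\]
for some probability measure $\rho_0$.
\end{enumerate}
For instance, $\mu_0^\gamma$ may be any fixed rotation-invariant Schwartz density. No smallness and no preparation of the velocities is required. By $\mu^\gamma\in\calC^1([0,\infty);\mathcal S(\R^4))$ we denote the unique, rotation-invariant solution of \eqref{eq:kinetic} (see Appendix~\ref{app:WP}).

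For radial probability measures $\rho_t$, we define the cumulated mass and the point mass by
\[
M(t,z):=\rho_t(\{|x|^2\le z\})\,,\qquad m(t):=\rho_t(\{0\})=M(t,0)\,.
\]
Away from the origin, \eqref{eq:KS} takes the well-known form
\begin{equation}\label{eq:mass}
\pa_tM=\pa_z\bigl(4z\,\pa_zM+\chi\,q(M)\bigr)\,,\qquad z>0\,.
\end{equation}

\begin{definition}\label{def:admissible}
A narrowly continuous curve $(\rho_t)_{t\in[0,T)}$ of radial probability measures is a radial solution of \eqref{eq:KS} if \eqref{eq:mass} holds in distributions on $(0,T)\times(0,\infty)$. It is admissible if, for almost every $t$, either $m(t)=0$ or $m(t)\ge m_*$. Its collapse time is $t_c:=\inf\{t: m(t)\ge m_*\}$, with $\inf\emptyset=\infty$.
\end{definition}

A classical radial solution is admissible for as long as it exists. Our first result is the global overdamped limit.

\begin{theorem}\label{thm:limit}
Let $\chi>0$ and assume \textup{(\textbf{A})}. Then \eqref{eq:KS} has a unique admissible solution $\rho$ on $[0,\infty)$ with initial datum $\rho_0$, and
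\[
\lim_{\gamma\to\infty}\ \sup_{t\in[0,T]}\d_2(\rho_t^\gamma,\rho_t)=0\qquad\text{for every }T>0\,.
\]
If $\chi\le4$, then $t_c=\infty$. If $\chi>4$, then $t_c\le(\chi-4)^{-1}\int|x|^2\,d\rho_0$. In that case $m=0$ almost everywhere on $(0,t_c)$, $m$ is nondecreasing and larger than $m_*$ on $(t_c,\infty)$, and $m(t)\to1$ as $t\to\infty$.
\end{theorem}

The second result describes the inside of the point mass in terms of the single function $m$. For $\chi>4$ and $t,s\ge0$, set
\begin{equation}\label{eq:Psi}
Q(t):=\int_0^tq(m(\tau))\,d\tau\,,\qquad \Psi(t,s):=\sup_{\tau>t_c}\Bigl[Q(\tau)+q(m(\tau))(t-\tau)-m(\tau)^2s\Bigr]_+\,.
\end{equation}
The function $\Psi$ is convex, and nonincreasing in $s$. We define $N(t,s):=\sqrt{-\pa_s\Psi(t,s)}$ using the right derivative, so that $N(t,\cdot)$ is nonincreasing.

\begin{theorem}\label{thm:core}
Let $\chi>4$, assume \textup{(\textbf{A})}, and let $T>0$.
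\begin{enumerate}[label=\textup{(\roman*)}]
\item (Mass profile) We have
\[
\lim_{\gamma\to\infty}\ \sup_{t\in[0,T]}\int_0^\infty\Bigl|\rho_t^\gamma\bigl(B_{\exp(-\gamma^2s)}\bigr)-N(t,s)\Bigr|\,ds=0\,.
\]
\item (Velocities) Let $\theta(t,s):=\frac\chi4\bigl(N(t,s-)+N(t,s)\bigr)$ for $s>0$. For every continuous function $\Theta(t,s,x,v)$ with $|\Theta|\le C(1+|v|^2)$,
\begin{align*}
\lim_{\gamma\to\infty}\int_0^T\E_t\,\Theta(t,\sigma_+,x,v)\,dt&=\int_0^T\!\!\int_{\{x\ne0\}}\int_{\R^2}\Theta(t,0,x,v)\,\scrN_1(dv)\,\rho_t(dx)\,dt\\
&\quad+\int_0^T\!\!\int_{(0,\infty)}\int_{\R^2}\Theta(t,s,0,v)\,\scrN_{\theta(t,s)}(dv)\,(-\pa_sN)(t,ds)\,dt\,.
\end{align*}
\end{enumerate}
\end{theorem}

We add three remarks on these statements.

\begin{remark}[Size of the core]
By \eqref{eq:Psi}, $N(t,s)\ge m_*$ for $s<S(t)$ and $N(t,s)=0$ for $s\ge S(t)$, where
\[
S(t):=\sup_{\tau>t_c}\frac{\bigl[Q(\tau)+q(m(\tau))(t-\tau)\bigr]_+}{m(\tau)^2}
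\]
is positive for $t>t_c$. Hence, for such $t$ and small $\delta>0$, the ball of radius $e^{-\gamma^2(S(t)-\delta)}$ asymptotically holds at least the critical mass, and the ball of radius $e^{-\gamma^2(S(t)+\delta)}$ is asymptotically empty. Since $Q(\tau)\le\tau q(m(\tau))$ and $m(\tau)\to1$, we have $S(t)/t\to1-4/\chi$ as $t\to\infty$.
\end{remark}

\begin{remark}[The core is hot]
Theorem~\ref{thm:core}(ii) gives $\E_t|v|^2\rightharpoonup2+\frac\chi2q(m(t))$ weakly in time. The limit exceeds $2$ for $t>t_c$. So the unit-temperature Maxwellian ansatz fails after the collapse, although it remains valid away from the origin.
\end{remark}

\begin{remark}[Scope]
Rotational symmetry is used in the formula for the force, in the dispersive estimate and in the comparison principle. We make no claim for non-symmetric data or in higher dimensions, and we do not obtain a rate of convergence.
\end{remark}

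\subsubsection*{Outline of the paper}
Section~\ref{sec:uniform} contains the uniform-in-$\gamma$ estimates and the comparison of the two depths. Section~\ref{sec:budget} passes to the limit on the logarithmic scale and closes the energy balance. Theorem~\ref{thm:limit} is proved in Section~\ref{sec:limit}, and Theorem~\ref{thm:core} in Section~\ref{sec:core}. Appendix~\ref{app:WP} recalls the well-posedness of \eqref{eq:kinetic}.

\section{Uniform-in-\texorpdfstring{$\gamma$}{gamma} estimates}\label{sec:uniform}

We fix $T>0$ and put $L:=T+1$. Constants $C$ may depend on $T$, $\chi$ and the bounds in (\textbf{A}), but not on $\gamma$ or $t\in[0,T]$. We often drop the superscript from $\mu^\gamma$, and we set
\[
\hat\sigma:=\min\{\sigma_+,L\}\,,\qquad\hat a:=\min\{a_+,L\}\,,\qquad J:=|\nabla_v\log\mu_t|^2\,.
\]
Since $\mu_t$ is a nonnegative Schwartz function, $\E_tJ$ is finite and locally bounded in $t$ for each $\gamma$.

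\subsection{Balance laws}
Let $M^\gamma$ be the cumulated mass of $\rho^\gamma$. Newton's theorem gives
\begin{equation}\label{eq:Newton}
\sfF(x,\rho_t^\gamma)=-\chi M^\gamma(t,|x|^2)\frac x{|x|^2}\,.
\end{equation}
It also allows us to replace $|x-y|$ by $\max\{|x|,|y|\}$ in the potential energy, so that
\[
W(t):=-\frac1{2\gamma^2}\iint K(x-y)\,d\rho_t^\gamma d\rho_t^\gamma=\frac\chi2\iint\min\{\sigma(x),\sigma(y)\}\,d\rho_t^\gamma d\rho_t^\gamma\,.
\]

\begin{lemma}\label{lem:balance}
The following identities hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item (Energy)
\begin{equation}\label{eq:energy}
\frac{\E_t|v|^2}{2\gamma^2}+\int_0^t\bigl(\E_\tau|v|^2-2\bigr)\,d\tau=W(t)-W(0)+\frac{\E_0|v|^2}{2\gamma^2}\,.
\end{equation}
\item (Virial) Let $\varphi(x)=\psi(|x|^2)$, where $\psi\in\calC_c^\infty([0,\infty))$ or $\psi(z)=z$. With $R_\varphi(t):=\E_t[D^2\varphi\,v\cdot v+\sfF\cdot\nabla\varphi]$,
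\begin{gather}
\frac d{dt}\E_t\bigl[\varphi+\gamma^{-1}v\cdot\nabla\varphi\bigr]=R_\varphi(t)\,,\label{eq:virial}\\
\E_t\varphi=\E_0\varphi+\frac{1-e^{-\gamma^2t}}\gamma\,\E_0[v\cdot\nabla\varphi]+\int_0^t\bigl(1-e^{-\gamma^2(t-\tau)}\bigr)R_\varphi(\tau)\,d\tau\,.\label{eq:Duhamel}
\end{gather}
\item (Casimirs) For $h\in\calC^2(\R)$ with $h'$ and $h''$ bounded,
\begin{equation}\label{eq:Casimir}
\frac d{dt}\E_th(a)=\E_t\Bigl[h'(a)\Bigl(1-\frac J2\Bigr)\Bigr]-\frac1{4\gamma^2}\E_t\bigl[h''(a)J\bigr]\,.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), combine $\frac12\frac d{dt}\E_t|v|^2=\gamma\E_t[v\cdot\sfF]+\gamma^2(2-\E_t|v|^2)$ with $\gamma^2W'=\gamma\E_t[v\cdot\sfF]$.

For (ii), the function $y=\E_t\varphi$ satisfies $y'=\gamma\E_t[v\cdot\nabla\varphi]$ and $\gamma^{-2}y''+y'=R_\varphi$. This is \eqref{eq:virial}, and solving the differential equation gives \eqref{eq:Duhamel}.

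For (iii), the Hamiltonian part of \eqref{eq:kinetic} preserves $\iint\beta(\mu)$, so that
\[
\frac d{dt}\iint\beta(\mu)\,dxdv=\gamma^2\iint\Bigl(2\bigl(\mu\beta'(\mu)-\beta(\mu)\bigr)-\beta''(\mu)|\nabla_v\mu|^2\Bigr)\,dxdv\,.
\]
Take $\beta(\mu)=\mu h(a)$. Then $\mu\beta'-\beta=\mu h'/(2\gamma^2)$ and $\mu\beta''=h'/(2\gamma^2)+h''/(4\gamma^4)$. To justify this choice, replace $\log\mu$ by $\log(\mu+\eta)$ and let $\eta\to0$ by dominated convergence.
\end{proof}

The test function in \eqref{eq:virial} is the first-order expansion of Kramers' coarse-grained observable $\varphi(x+v/\gamma)$, on which \cite{CT22} is based.

\begin{lemma}\label{lem:bounds}
We have
\[
\sup_{t\in[0,T]}\E_t\bigl[|x|^2+\gamma^{-2}|v|^2\bigr]+\int_0^T\E_t\bigl[|v|^2+J\bigr]\,dt\le C\,.
\]
Moreover, as $\gamma\to\infty$,
\[
\E_0\bigl[|\sigma|+|a|\bigr]\to0\,,\qquad\sup_{t\in[0,T]}\Bigl\{\E_t\bigl[|\sigma-\hat\sigma|+|a-\hat a|\bigr]+\Pp_t(\sigma>L)\Bigr\}\to0\,.
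\]
\end{lemma}

\begin{proof}
The maximum principle gives $\|\mu_t\|_{L^\infty}\le Ce^{2\gamma^2t}$, that is, $a\le t+C\gamma^{-2}$. For all $r,R>0$ we have $\Pp_t(|x|\le r)\le\pi^2r^2R^2\|\mu_t\|_{L^\infty}+R^{-2}\E_t|v|^2$. Optimizing in $R$, we obtain
\begin{equation}\label{eq:tail}
\Pp_t(\sigma\ge s)\le C\bigl(\E_t|v|^2\bigr)^{1/2}e^{\gamma^2(t-s)}\,.
\end{equation}
Integration in $s$ yields
\[
\E_t\sigma_+\le t+C\gamma^{-2}\bigl(1+\log(1+\E_t|v|^2)\bigr)\,.
\]
Since $\sigma_-\le\gamma^{-2}|x|^2$, it follows that $\E_0|\sigma|+|W(0)|\le C\gamma^{-2}$. It also follows that
\[
W(t)\le\frac\chi2\E_t\sigma_+\le C+\frac{\E_t|v|^2}{4\gamma^2}\,.
\]
Inserting this into \eqref{eq:energy} gives the two bounds on $|v|^2$. The bound on $\E_t|x|^2$ follows from \eqref{eq:Duhamel} with $\varphi=|x|^2$, for which $R_\varphi=2\E_t|v|^2-\chi$. Together with \eqref{eq:tail}, these bounds imply the assertions on $\sigma$.

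With $w=(1+|x|^2+|v|^2)^{-3}\in L^1(\R^4)$ we have $(\log\mu)_-\le w/\mu-\log w$. By Jensen's inequality, $\E_ta_-\le C\gamma^{-2}(1+\log\gamma)$. This and the upper bound on $a$ imply the assertions on $a$. Finally, \eqref{eq:Casimir} with $h(a)=a$ gives $\int_0^T\E_tJ\,dt=2(T+\E_0a-\E_Ta)\le C$.
\end{proof}

In particular, \eqref{eq:tail} at $t=0$ shows that $\rho_0(\{0\})=0$.

\subsection{Comparison of the two depths}
The inequality $\sigma\le a+o(1)$ is a volume constraint. The converse says that the core is neither cold nor concentrated on thin rings. We prove it with an interaction functional of the type introduced by Bony \cite{Bony87} for one-dimensional kinetic models.

\begin{proposition}\label{prop:depths}
For every $\delta>0$, as $\gamma\to\infty$,
\[
\textup{(i)}\quad\sup_{t\in[0,T]}\Pp_t(\sigma>a+\delta)\to0\,,\qquad\qquad\textup{(ii)}\quad\int_0^T\Pp_t(a>\sigma+\delta)\,dt\to0\,.
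\]
\end{proposition}

\begin{proof}
Note that $|x|^2\mu=e^{2\gamma^2(a-\sigma)}$.

(i) By Lemma~\ref{lem:bounds}, the set $\{|v|\le\gamma^2,\ e^{-\gamma^2L}\le|x|\le\gamma\}$ has probability $1-o(1)$, uniformly in $t$. The part of this set on which $\mu<e^{-2\gamma^2\delta}|x|^{-2}$ has probability at most $2\pi^2\gamma^4(\gamma^2L+\log\gamma)e^{-2\gamma^2\delta}$.

(ii) Write $\rho=\rho_t^\gamma(x)$. Where $\rho>0$, consider the probability density $\mu_t(x,\cdot)/\rho$ in $v$. Let $V(t,x)$ be the variance of $v\cdot x/|x|$ and let $\bar J(t,x)$ be the mean of $J$ under this density. By rotational symmetry, the function $M^\gamma=M^\gamma(t,|x|^2)$ satisfies
\[
\nabla_xM^\gamma=2\pi\rho\,x\,,\qquad\pa_tM^\gamma=-2\pi\gamma\int_{\R^2}(x\cdot v)\,\mu_t\,dv\,.
\]
Therefore $A(t):=\E_t[M^\gamma\,x\cdot v]$ satisfies
\[
\gamma^{-1}A'+\gamma A=2\pi\,\E_t\bigl[|x|^2\rho V\bigr]+\E_t\bigl[M^\gamma|v|^2-\chi(M^\gamma)^2\bigr]\,.
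\]
Since $|A|\le C(\E_t|v|^2)^{1/2}$ and $0\le M^\gamma\le1$, Lemma~\ref{lem:bounds} gives
\[
\int_0^T\E_t\bigl[|x|^2\rho V\bigr]\,dt\le C\gamma\,.
\]
The Cram\'er--Rao inequality gives $V\bar J\ge1$. The Sobolev inequality in $v\in\R^2$ gives
\[
\|\mu_t(x,\cdot)\|_{L^2}\le\|\nabla_v\mu_t(x,\cdot)\|_{L^1}\le\rho\bar J^{1/2}\,,
\]
and hence $\E_t[\mu/\rho]\le\E_t\bar J=\E_tJ$. We now write $|x|^2\mu\le(|x|^2\rho V)\cdot\bar J\cdot(\mu/\rho)$ and apply H\"older's inequality:
\[
\int_0^T\E_t\,e^{\frac23\gamma^2(a-\sigma)}\,dt=\int_0^T\E_t\bigl[(|x|^2\mu)^{1/3}\bigr]\,dt\le C\gamma^{1/3}\,.
\]
The claim follows from Markov's inequality.
\end{proof}

\section{The energy balance on the logarithmic scale}\label{sec:budget}

\subsection{Limit measures}
We start from an arbitrary sequence $\gamma\to\infty$ and extract subsequences without relabeling. Let $Z:=[0,T]\times[0,L]$, with coordinates $(t,s)$. We define three measures:
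\begin{itemize}
\item $\Pi^\gamma$ on $Z\times\R^4$ is the image of $\mu_t\,dxdvdt$ under $(t,\hat\sigma,x,v)$;
\item $\calK^\gamma$ on $Z$ is the image of $|v|^2\mu_t\,dxdvdt$ under $(t,\hat\sigma)$;
\item $\calJ^\gamma$ on $Z$ is the image of $J\mu_t\,dxdvdt$ under $(t,\hat a)$.
\end{itemize}
By Lemma~\ref{lem:bounds}, we may assume that they converge narrowly to finite measures $\Pi$, $\calK$ and $\calJ$.

For $h$ as in \eqref{eq:Casimir}, the functions $t\mapsto\E_th(a)$ are bounded in $BV(0,T)$, and they differ from $\E_th(\hat a)$ by $o(1)$. By Helly's theorem, we may assume that for every $t$ the law of $\hat a$ under $\mu_t$ converges to a probability measure $\nu_t$ on $[0,L]$. By Proposition~\ref{prop:depths},
\begin{equation}\label{eq:close}
\int_0^T\E_t|\hat\sigma-\hat a|\,dt\to0\,.
\end{equation}
Hence the $(t,s)$-marginal of $\Pi$ is $\nu:=dt\,\nu_t(ds)$, and we disintegrate $\Pi=\Pi_{t,s}(dxdv)\,\nu(dtds)$. Since $|x|\le e^{-\gamma^2\hat\sigma}$ whenever $\hat\sigma>0$, we have $x=0$ for $\Pi$-almost every point with $s>0$.

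We call $t\in(0,T)$ \emph{good} if $\calK$ and $\calJ$ do not charge $\{t\}\times[0,L]$, and if
\[
\E_t|\hat\sigma-\hat a|+\gamma^{-2}\E_t|v|^2\to0\,.
\]
After a further extraction, almost every $t$ is good. We set
\[
n(t,s):=\nu_t((s,L])\,,\qquad\bar n(t,s):=n(t,s)+\tfrac12\nu_t(\{s\})\,,\qquad\hat m(t):=n(t,0)\,.
\]
Note that $\bar n>0$ holds $\nu$-almost everywhere. By symmetrization, for bounded Borel functions $g$,
\begin{equation}\label{eq:sym}
2\int g\,\bar n\,d\nu_t=\iint g(\min\{s,s'\})\,\nu_t(ds)\nu_t(ds')\,,\qquad\text{so}\qquad\int_{(s,L]}2\bar n\,d\nu_t=n(t,s)^2\,.
\end{equation}
Finally, $k$ and $j$ denote the densities with respect to $\nu$ of the absolutely continuous parts of $\calK$ and $\calJ$.

\begin{lemma}\label{lem:relations}
The limit measures satisfy the following relations.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For good $t$, $\;(\calK-2\nu)([0,t]\times[0,L])=\frac\chi2\int_0^Ln(t,s)^2\,ds$.
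\item $\calK=\chi\bar n\,\nu$ on $[0,T)\times(0,L]$.
\item For good $t$, $\;n(t,s)\,ds=(\nu-\frac12\calJ)([0,t]\times ds)$ as measures on $[0,L]$. In particular, $\calJ=2\nu$ on $[0,T)\times\{0\}$.
\item For $\nu$-almost every $(t,s)$, and all $b=\lambda v+c(x,v)$ with $\lambda\in\R$ and $c\in\calC_c^1(\R^4;\R^2)$,
\[
j\ge\int\bigl(2\nabla_v\cdot b-|b|^2\bigr)\,d\Pi_{t,s}\,,\qquad k\ge\int|v|^2\,d\Pi_{t,s}\,.
\]
In particular, $jk\ge4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) At a good time, the law of $\hat\sigma$ converges to $\nu_t$. By Lemma~\ref{lem:bounds},
\[
W(t)\to\frac\chi2\iint\min\{s,s'\}\,d\nu_td\nu_t=\frac\chi2\int_0^Ln^2\,ds\,.
\]
It remains to pass to the limit in \eqref{eq:energy}.

(ii) Let $g\in\calC^\infty(\R)$ vanish on $(-\infty,\delta]$ for some $\delta>0$ and be constant on $[L,\infty)$, so that $g(\sigma)=g(\hat\sigma)$. Let $\varphi$ be the compactly supported radial function with $\nabla\varphi=g(\sigma)x$. It is smooth, and $|\varphi|+|\nabla\varphi|\le C_ge^{-\gamma^2\delta}$. By \eqref{eq:virial}, $\int_0^tR_\varphi\,d\tau\to0$. On the other hand,
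\[
D^2\varphi\,v\cdot v=g(\sigma)|v|^2-\gamma^{-2}g'(\sigma)\frac{(x\cdot v)^2}{|x|^2}\,,\qquad
\E_\tau[\sfF\cdot\nabla\varphi]=-\frac\chi2\iint g(\min\{\sigma(x),\sigma(y)\})\,d\rho_\tau^\gamma d\rho_\tau^\gamma\,.
\]
With \eqref{eq:sym}, we find that $\int_{[0,t]\times[0,L]}g\,d(\calK-\chi\bar n\nu)=0$ for every good $t$. This proves (ii).

(iii) Let $g\in\calC^\infty(\R)$ be constant on $(-\infty,0]$ and on $[L,\infty)$, so that $g(a)=g(\hat a)$. Such functions are dense in $\calC([0,L])$. Integrate \eqref{eq:Casimir} over $[0,t]$ with $h(s)=\int_0^sg$. The term containing $h''$ is $O(\gamma^{-2})$, and $\E_0h(a)\to0$. Hence
\[
\int_0^Lg\,n(t,s)\,ds=\int h\,d\nu_t=\int_{[0,t]\times[0,L]}g\,d\bigl(\nu-\tfrac12\calJ\bigr)\,.
\]
The last assertion of (iii) holds because $n\,ds$ does not charge $\{0\}$.

(iv) Let $b\in\calC^1(\R^4;\R^2)$ be bounded with bounded gradient, and let $0\le g\in\calC(Z)$. Multiply the inequality $J\ge-2b\cdot\nabla_v\log\mu-|b|^2$ by $g(t,\hat a)\mu$ and integrate. On the right-hand side, we may replace $g(t,\hat a)$ by $g(t,\hat\sigma)$ at a cost $o(1)$. Indeed, their difference tends to zero in $L^2(\mu_t\,dt)$ by \eqref{eq:close}, while $\nabla_v\log\mu$ is bounded in that space. Since $\hat\sigma$ does not depend on $v$, we can then integrate by parts, and in the limit
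\[
\int g\,d\calJ\ge\int g\,\bigl(2\nabla_v\cdot b-|b|^2\bigr)\,d\Pi\,.
\]
By lower semicontinuity, we also have $\int g\,d\calK\ge\int g|v|^2\,d\Pi$. A cut-off in $v$ therefore extends the former inequality to $b=\lambda v+c$. Taking absolutely continuous parts, for a countable dense family of pairs $(\lambda,c)$, we obtain the two pointwise inequalities. With $c=0$ they give $j\ge4\lambda-\lambda^2k$ for all $\lambda$, and hence $jk\ge4$.
\end{proof}

\subsection{Closing the balance}
Relation (iii) describes the evolution of $n$, whereas the energy involves $n^2$. The next lemma is the chain rule that connects them.

\begin{lemma}\label{lem:chain}
For good $t$ and $0\le w\in\calC([0,L])$,
\[
\int_0^Lw(s)\,n(t,s)^2\,ds\le\int_{[0,t]\times(0,L]}w\,\bar n\,(2-j)\,d\nu\,.
\]
\end{lemma}

\begin{proof}
Extend $n$ by zero outside $[0,L]$, and extend $w$ to a bounded, continuous, nonnegative function on $\R$. Let $\omega_\eta\ge0$ be an even mollifier, and define
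\[
n_\eta(\tau,s):=\int_{[0,\tau]\times(0,L]}\omega_\eta(s-s')\,\bigl(\nu-\tfrac12\calJ\bigr)(d\tau'ds')\,.
\]
For fixed $s$, this is a right-continuous $BV$ function of $\tau$ that vanishes for $\tau<0$. By Lemma~\ref{lem:relations}(iii), it equals $(\omega_\eta\star n(\tau,\cdot))(s)$ at good times, so it is nonnegative for all $\tau<T$. Since the singular part of $\calJ$ is nonnegative,
\[
\pa_\tau n_\eta\le G_\eta(\tau,s)\,d\tau\,,\qquad G_\eta(\tau,s):=\int_{(0,L]}\omega_\eta(s-s')\bigl(1-\tfrac12j(\tau,s')\bigr)\,\nu_\tau(ds')\,.
\]
The product rule $\pa_\tau(n_\eta^2)=(n_\eta(\tau)+n_\eta(\tau-))\,\pa_\tau n_\eta$ then gives $n_\eta(t,s)^2\le2\int_0^tn_\eta G_\eta\,d\tau$. We multiply by $w$ and integrate in $s$:
\[
\int_\R w\,n_\eta(t,s)^2\,ds\le\int_{[0,t]\times(0,L]}\bigl(\omega_\eta\star(w\,n_\eta)\bigr)(2-j)\,d\nu\,.
\]
The kernel $\omega_\eta\star\omega_\eta$ is even, and $\bar n$ is the mean of the one-sided limits of $n$ at each $s>0$. Hence, for good $\tau$, $\omega_\eta\star(w\,n_\eta)\to w\bar n$ boundedly at every $s\in(0,L]$. Since $j\in L^1(\nu)$, we conclude by dominated convergence.
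\end{proof}

We can now prove the central statement of the paper.

\begin{proposition}\label{prop:budget}
Set $\theta:=1$ on $\{s=0\}$ and $\theta:=\frac\chi2\bar n$ on $\{s>0\}$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $\nu$-almost every $(t,s)$, the measure $\Pi_{t,s}$ is the product of its $x$-marginal with $\scrN_{\theta(t,s)}$.
\item We have $\calK=2\theta\nu$ on $[0,T)\times[0,L]$. For every $t<T$ and every continuous $\Theta$ with $|\Theta|\le C(1+|v|^2)$,
\[
\int_{\{\tau\le t\}}\Theta\,d\Pi^\gamma\to\int_{\{\tau\le t\}}\Theta\,d\Pi\,.
\]
\item For good $t$ and every $s\in[0,L]$,
\begin{equation}\label{eq:conservation}
\int_s^Ln(t,s')^2\,ds'=\int_0^tq(n(\tau,s))\,d\tau\,.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
We use Lemma~\ref{lem:relations} throughout. On $\{s>0\}$ we have $k=\chi\bar n$, and hence $j\ge m_*/\bar n$. On $\{s=0\}$ we have $j=2$, and hence $k\ge2$, so that $\calK\ge2\nu$ there. For good $t$, Lemma~\ref{lem:chain} gives
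\begin{align*}
\int_0^Ln(t,s)^2\,ds&\le\int_{[0,t]\times(0,L]}\bar n(2-j)\,d\nu\le\int_{[0,t]\times(0,L]}(2\bar n-m_*)\,d\nu\\
&=\frac2\chi(\calK-2\nu)([0,t]\times(0,L])\le\frac2\chi(\calK-2\nu)([0,t]\times[0,L])=\int_0^Ln(t,s)^2\,ds\,.
\end{align*}
Thus all three inequalities are equalities. The third one gives $\calK=2\nu$ on $[0,t]\times\{0\}$, and the second one gives $j=m_*/\bar n$ on $[0,t]\times(0,L]$. Letting $t\uparrow T$, we obtain $\calK=2\theta\nu$ and $j=2/\theta$ on $[0,T)\times[0,L]$.

Next we apply Lemma~\ref{lem:relations}(iv) with $b=v/\theta$. This yields $\int|v|^2\,d\Pi_{t,s}\ge2\theta=k$, so equality holds. In particular, no second moment in $v$ is lost in the narrow convergence $\Pi^\gamma\to\Pi$ on $\{\tau\le t\}$, which proves (ii). With $b=v/\theta+\varepsilon c$, the same inequality becomes
\[
0\ge2\varepsilon\int\Bigl(\nabla_v\cdot c-\frac{v\cdot c}\theta\Bigr)\,d\Pi_{t,s}-\varepsilon^2\int|c|^2\,d\Pi_{t,s}\qquad\text{for all }\varepsilon\in\R\,.
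\]
The first integral must vanish for every $c$. This means $\nabla_v(e^{|v|^2/(2\theta)}\Pi_{t,s})=0$ in distributions, which proves (i).

Finally, the linear functional
\[
w\mapsto\int_{[0,t]\times(0,L]}w\,(2\bar n-m_*)\,d\nu-\int_0^Lw\,n(t,s)^2\,ds
\]
on $\calC([0,L])$ is nonnegative by Lemma~\ref{lem:chain}, and it vanishes at $w=1$. Hence it is identically zero. Letting $w$ increase to $1_{(s,L]}$ and using \eqref{eq:sym}, we obtain (iii).
\end{proof}

For later use, we record that \eqref{eq:sym} gives
\begin{equation}\label{eq:excess}
\int_{[0,L]}(\theta-1)\,d\nu_t=\frac\chi4\,q(\hat m(t))\,.
\end{equation}

\section{The limiting equation beyond blow-up}\label{sec:limit}

\subsection{A comparison principle}
Bounded distributional solutions of \eqref{eq:mass} are smooth in $\{t>0,z>0\}$, by interior parabolic regularity. Admissibility acts at $z=0$ in the same way as the boundary condition of \cite{BLN79} for scalar conservation laws.

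\begin{lemma}\label{lem:comparison}
Let $M,\widetilde M\in\calC([t_0,T);L^1_{loc}(0,\infty))$ solve \eqref{eq:mass}, take values in $[0,1]$ and be nondecreasing in $z$. Denote their limits at $z=0$ by $m(t)$ and $\widetilde m(t)$. Suppose that $\widetilde m(t)\in\{0\}\cup[m_*,\infty)$ for almost every $t$. If $\widetilde M\le M$ at time $t_0$, then $\widetilde M\le M$ on $[t_0,T)$.

In particular, admissible solutions are uniquely determined by their initial data.
\end{lemma}

\begin{proof}
Let $D:=(\widetilde M-M)_+$ and $b:=\chi(M+\widetilde M-m_*)$. Kato's inequality gives $\pa_tD\le\pa_z(4z\pa_zD+bD)$ in distributions. Let $\eta\in\calC_c^\infty([0,\infty))$ be nonincreasing and equal to one near zero. Put $w(z):=(1+z)^{-2}$ and $u(z):=w(z)(1-\eta(z/\delta))$. Then
\[
\frac d{dt}\int_0^\infty uD\,dz\le\int_0^\infty\bigl(4(zu')'-bu'\bigr)D\,dz\,.
\]
The terms in which no derivative falls on $\eta$ are bounded by $C\int wD\,dz$. In the other terms we substitute $z=\delta y$. As $\delta\to0$, their sum converges boundedly to
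\[
D(t,0+)\int_0^\infty\bigl(-4(y\eta')'+b(t,0+)\,\eta'\bigr)\,dy=-\chi\,(m+\widetilde m-m_*)(\widetilde m-m)_+\,.
\]
This is nonpositive for almost every $t$, because $\widetilde m>m$ forces $\widetilde m\ge m_*$. Gr\"onwall's lemma now gives $\int wD\,dz=0$.
\end{proof}

The lemma also shows that the admissible solution has the smallest cumulated mass among all radial solutions with the same datum. The next statement does not assume admissibility.

\begin{lemma}\label{lem:persistence}
For any radial solution on $[0,T)$, the function $m$ is nondecreasing and at least $m_*$ on $(t_c,T)$. If $\chi>4$, then $m>m_*$ on $(t_c,T)$. If, moreover, $t_c<T=\infty$, then $m(t)\to1$ as $t\to\infty$.
\end{lemma}

\begin{proof}
If $m(t_1)\ge m_*$, then Lemma~\ref{lem:comparison} with the constant solution $\widetilde M\equiv m(t_1)$ gives $m(t)\ge m(t_1)$ for $t\ge t_1$. This proves the first claim.

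For $t>t_c$ we have $M\ge m_*$, and therefore
\[
\pa_tM=4z\pa_z^2M+2\chi M\pa_zM\ge4z\pa_z^2M+8\pa_zM\,.
\]
Thus $H_t(y):=M(t,|y|^2)$ is a bounded supersolution of the heat equation on $\R^4\setminus\{0\}$. We apply the maximum principle to $H+\varepsilon(|y|^{-2}+|y|^2+8t)$, and let $\varepsilon\to0$ and then $y\to0$. This gives
\[
m(t)\ge\bigl(e^{(t-t_1)\Delta}H_{t_1}\bigr)(0)\qquad\text{for }t>t_1>t_c\,.
\]
Since $H_{t_1}\ge m_*$ and $H_{t_1}(y)\to1>m_*$ as $|y|\to\infty$, the other claims follow.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
We fix $T$ and work along the subsequence of Section~\ref{sec:budget}.

\emph{Step 1: Compactness.} By Proposition~\ref{prop:budget}(ii) and \eqref{eq:excess},
\begin{equation}\label{eq:kinetic-limit}
\int_0^t\E_\tau|v|^2\,d\tau\to\int_0^t\Bigl(2+\frac\chi2q(\hat m(\tau))\Bigr)\,d\tau\,.
\end{equation}
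The convergence is locally uniform on $[0,T)$, because the left-hand side is monotone in $t$ and the limit is Lipschitz. For $\varphi$ as in Lemma~\ref{lem:balance}(ii), we have $|R_\varphi|\le C_\varphi(1+\E_t|v|^2)$ by \eqref{eq:Newton}. Hence \eqref{eq:Duhamel} shows that the functions $t\mapsto\E_t\varphi$ are asymptotically equicontinuous, and that
\begin{equation}\label{eq:approx}
\E_t\varphi-\E_0\varphi-\int_0^tR_\varphi\,d\tau\to0\qquad\text{locally uniformly on }[0,T)\,.
\end{equation}
The measures $\rho_t^\gamma$ are radial and have bounded second moments. After a further extraction, they therefore converge narrowly, locally uniformly on $[0,T)$, to a narrowly continuous curve $\rho$ starting from $\rho_0$. The $(t,x)$-marginal of $\Pi$ is $dt\,\rho_t$. Since $x=0$ on $\{s>0\}$, we have $\hat m\le m$ almost everywhere.

\emph{Step 2: The equation.} Let $\varphi=\psi(|x|^2)$ with $\psi\in\calC_c^\infty([0,\infty))$. By Proposition~\ref{prop:budget} and \eqref{eq:excess},
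\[
\int_0^t\E_\tau\bigl[D^2\varphi\,v\cdot v\bigr]\,d\tau\to\int_{\{\tau\le t\}}\theta\,\Delta\varphi\,d\Pi=\int_0^t\Bigl(\int\Delta\varphi\,d\rho_\tau+\chi\psi'(0)\,q(\hat m(\tau))\Bigr)\,d\tau\,.
\]
By \eqref{eq:Newton} and the narrow convergence,
\[
\E_\tau[\sfF\cdot\nabla\varphi]=-\chi\iint\psi'(\max\{|x|^2,|y|^2\})\,d\rho_\tau^\gamma d\rho_\tau^\gamma\to\chi\int_0^\infty\psi''(z)M(\tau,z)^2\,dz\,.
\]
We insert both limits into \eqref{eq:approx}, use $\Delta\varphi=4z\psi''+4\psi'$, and write $u=-\psi'$. For every $u\in\calC_c^\infty([0,\infty))$, this gives
\begin{equation}\label{eq:weak}
\Bigl[\int_0^\infty uM\,dz\Bigr]_0^t=\int_0^t\Bigl(\int_0^\infty\bigl(4(zu')'M-\chi u'q(M)\bigr)\,dz-\chi\,u(0)\,q(\hat m)\Bigr)\,d\tau\,.
\end{equation}
In particular, $\rho$ is a radial solution.

Now take $u(z)=\eta(z/\delta)$, with $\eta$ as in the proof of Lemma~\ref{lem:comparison}. As $\delta\to0$, the left-hand side of \eqref{eq:weak} vanishes, and the inner integral on the right converges boundedly to $\chi q(m)$. Hence
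\begin{equation}\label{eq:flux}
q(\hat m(t))=q(m(t))\qquad\text{for almost every }t\,.
\end{equation}
As $\delta\to\infty$, the inner integral converges boundedly to $\chi q(1)=\chi-4$. Since $\int|x|^2\,d\rho_t=\int_0^\infty(1-M)\,dz$, we obtain
\begin{equation}\label{eq:moment}
\int|x|^2\,d\rho_t=\int|x|^2\,d\rho_0+(4-\chi)t+\chi\int_0^tq(m(\tau))\,d\tau\,.
\end{equation}

\emph{Step 3: Admissibility.} By Lemma~\ref{lem:persistence}, $m\ge m_*$ on $(t_c,T)$. For almost every $\tau<t_c$, we have $\hat m\le m<m_*$, and thus $q(\hat m)\le0$. By \eqref{eq:conservation} with $s=0$, it follows that $n(t,\cdot)=0$, and so $\hat m(t)=0$, for every good $t<t_c$. Then \eqref{eq:flux} gives $q(m)=0$, that is, $m=0$, for almost every $t<t_c$. Thus $\rho$ is admissible.

\emph{Step 4: Conclusion.} By Lemma~\ref{lem:comparison}, the limit $\rho$ depends neither on the subsequence nor on $T$. So it is defined on $[0,\infty)$, and the whole family converges. Apply \eqref{eq:approx} with $\varphi=|x|^2$, for which $R_\varphi=2\E_t|v|^2-\chi$. By \eqref{eq:kinetic-limit} and \eqref{eq:flux}, $\E_t|x|^2$ converges locally uniformly to the right-hand side of \eqref{eq:moment}. Narrow convergence and convergence of second moments together give the convergence in $\d_2$.

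If $\chi<4$, then $m_*>1$, and so $t_c=\infty$. If $\chi=4$, then $q(m)=0$ almost everywhere. By \eqref{eq:moment} the second moment is then constant, and it is positive because $\rho_0(\{0\})=0$. Hence $m<1=m_*$ for all times. If $\chi>4$, then \eqref{eq:moment} on $[0,t_c)$ gives the bound on $t_c$, and Lemma~\ref{lem:persistence} gives the remaining assertions.
\end{proof}

\section{The structure of the point mass}\label{sec:core}

In this section $\chi>4$. We say that a Lipschitz function $U$ on $[0,T)\times[0,\infty)$ is a \emph{profile} if it is convex and nonincreasing in $s$, vanishes for $s\ge L$, and satisfies
\begin{equation}\label{eq:HJ}
\pa_tU=q\bigl(\sqrt{-\pa_sU}\bigr)\quad\text{a.e.},\qquad U(0,\cdot)=0\,,\qquad U(\cdot,0)=Q\,.
\end{equation}
Formula \eqref{eq:Psi} is a representation of Hopf type \cite{Hopf65} for this problem. The Hamiltonian in \eqref{eq:HJ} is not Lipschitz at zero, so we prove uniqueness directly.

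\begin{lemma}\label{lem:HJ}
The function $\Psi$ in \eqref{eq:Psi} is the only profile.
\end{lemma}

\begin{proof}
The function $\Psi$ is a supremum of affine functions of $(t,s)$, whose gradients lie in the compact set $\{(q(r),-r^2):r\in[0,1]\}$. Hence it is Lipschitz and convex, and it has a subgradient in this set at every point. So it solves the equation wherever it is differentiable.

By Theorem~\ref{thm:limit}, $Q$ is convex and vanishes on $[0,t_c]$. For $\tau>t_c$, the function $t\mapsto Q(\tau)+q(m(\tau))(t-\tau)$ is a supporting line of $Q$. Therefore $\Psi(\cdot,0)=Q$. Since $Q(\tau)\le\tau q(m(\tau))$ and $q(m)\le m^2$, we have $\Psi(t,s)=0$ for $s\ge t$. Thus $\Psi$ is a profile.

Let $U$ be another profile, and put $D:=U-\Psi$ and $p:=\sqrt{-\pa_sU}+\sqrt{-\pa_s\Psi}$. For fixed $t$, the function $p$ is nonincreasing in $s$, so it is positive on an interval $(0,s_0)$ and zero beyond it. Almost everywhere, we have $\pa_tD=0$ for $s>s_0$, and
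\[
\pa_tD=-c\,\pa_sD\,,\qquad c:=1-\frac{m_*}p\,,\qquad\text{for }s<s_0\,.
\]
The coefficient $c$ is nonincreasing in $s$, and $D(t,0)=0$. Hence, for almost every $t$,
\[
\frac d{dt}\int_0^L|D|\,ds=\lim_{s_1\uparrow s_0}\Bigl(-c(s_1)|D(t,s_1)|+\int_{(0,s_1]}|D|\,dc\Bigr)\le\limsup_{s_1\uparrow s_0}|c(s_1)|\,|D(t,s_1)|\,.
\]
The right-hand side vanishes because $|D(t,s_1)|\le(s_0-s_1)\,p(s_1)^2$. Since $D(0,\cdot)=0$, we conclude that $D=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Since $T$ is arbitrary, it suffices to prove both statements on compact subintervals of $[0,T)$, along the subsequence of Section~\ref{sec:budget}.

\emph{Step 1: Identification of $n$.} Let $U(t,s):=\int_0^tq(n(\tau,s))\,d\tau$, with $n=0$ for $s\ge L$. This function is Lipschitz in $t$. By \eqref{eq:conservation}, it equals $\int_s^\infty n(t,s')^2\,ds'$ at good times. Hence it is Lipschitz, convex and nonincreasing in $s$ for all $t$. Together with \eqref{eq:flux}, this shows that $U$ is a profile. By Lemma~\ref{lem:HJ}, $n(t,\cdot)=N(t,\cdot)$ for every good $t$.

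\emph{Step 2: Proof of \textup{(ii)}.} For almost every $t<t_c$, we have $\hat m=m=0$. For almost every $t>t_c$, we have $q(\hat m)=q(m)>0$, and hence again $\hat m=m$. So the $(t,x)$-marginal of the restriction of $\Pi$ to $\{s=0\}$ is $dt\,\rho_t|_{\{x\ne0\}}$. On $\{s>0\}$, we have $x=0$, $\nu_t=-\pa_sN$ and $\frac\chi2\bar n=\frac\chi4(N(t,s-)+N(t,s))$.

The statement with $\hat\sigma$ in place of $\sigma_+$ is therefore Proposition~\ref{prop:budget}(i)--(ii). We may replace $\hat\sigma$ by $\sigma_+$ because $\sup_t\Pp_t(\sigma>L)\to0$ and, by Proposition~\ref{prop:budget}(ii), $|v|^2$ is uniformly integrable.

\emph{Step 3: Proof of \textup{(i)}.} Since $\Psi$ is continuous and convex in $s$, we have $N(t',s)\to N(t,s)$ as $t'\to t$ at each continuity point $s>0$ of $N(t,\cdot)$. In particular, $t\mapsto N(t,\cdot)$ is continuous in $L^1$. It thus suffices to take $t_\gamma\to t\in[0,T)$ and to show that
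\[
n^\gamma(s):=\Pp_{t_\gamma}(\sigma>s)=\rho_{t_\gamma}^\gamma\bigl(B_{\exp(-\gamma^2s)}\bigr)
\]
converges to $N(t,\cdot)$ in $L^1(0,\infty)$. By Lemma~\ref{lem:bounds}, $\int_L^\infty n^\gamma\,ds\to0$.

For an upper bound, let $0<s_1<s_2<s$, where $s_1$ is a continuity point of $N(t,\cdot)$. Let $h$ be smooth and nondecreasing, equal to $0$ below $s_1$ and to $1$ above $s_2$. Let $t'<t$ be a good time, or $t'=0$ if $t=0$. By Proposition~\ref{prop:depths}(i) and \eqref{eq:Casimir},
\[
\limsup_{\gamma\to\infty}n^\gamma(s)\le\limsup_{\gamma\to\infty}\E_{t_\gamma}h(a)\le N(t',s_1)+\|h'\|_{L^\infty}(t-t')\,.
\]
Letting $t'\to t$ and then $s_1\uparrow s$, we obtain $\limsup n^\gamma\le N(t,\cdot)$ almost everywhere.

For a lower bound, Lemma~\ref{lem:bounds} and \eqref{eq:energy} give
\[
\frac\chi2\int_0^L(n^\gamma)^2\,ds=W(t_\gamma)+o(1)\ge\int_0^{t_\gamma}\bigl(\E_\tau|v|^2-2\bigr)\,d\tau+o(1)\,.
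\]
By \eqref{eq:kinetic-limit} and \eqref{eq:flux}, the right-hand side converges to $\frac\chi2Q(t)=\frac\chi2\int_0^LN(t,s)^2\,ds$. The two bounds together imply $(n^\gamma)^2\to N(t,\cdot)^2$ in $L^1(0,L)$, and hence $n^\gamma\to N(t,\cdot)$ in $L^1(0,L)$.
\end{proof}

\appendix

\section{Well-posedness for the kinetic equation}\label{app:WP}

Global solvability of the planar problem for fixed $\gamma$ is classical \cite{Deg86,VO90}. We recall Degond's argument in order to show that it applies in the Schwartz class. Here constants may depend on $\gamma$, $T$ and $\mu_0^\gamma$.

The difference of two Schwartz solutions satisfies a linear Gr\"onwall inequality in $L^1$, because $\sup_y\iint|x-y|^{-1}|\nabla_v\mu|\,dxdv<\infty$. This gives uniqueness, and hence rotational invariance. Local solutions are obtained by the usual iteration on the force, so it remains to bound the Schwartz seminorms on $[0,T]$.

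Let $y_k:=\|\langle v\rangle^k\mu_t\|_{L^\infty}$, where $\langle v\rangle=(1+|v|^2)^{1/2}$. The maximum principle gives $y_0\le C$ and
\[
y_3(t)\le C+C\int_0^t\bigl(y_3+\|\sfF\|_{L^\infty}y_2\bigr)\,d\tau\,.
\]
By interpolation, $y_2+\|\rho_t^\gamma\|_{L^\infty}\le Cy_3^{2/3}$ and $\|\sfF\|_{L^\infty}\le C\|\rho_t^\gamma\|_{L^\infty}^{1/2}\le Cy_3^{1/3}$. So the inequality is linear in $y_3$, and $y_3\le C$. Formula \eqref{eq:Newton} then gives $\|\nabla\sfF\|_{L^\infty}\le C\|\rho_t^\gamma\|_{L^\infty}\le C$.

We finally differentiate \eqref{eq:kinetic} $\ell$ times and apply the maximum principle with the weights $\langle(x,v)\rangle^k$, $k\ge3$. For $\ell\le1$, all coefficients arising from the force are already bounded. For $\ell\ge2$, the only new one is $\nabla^\ell\sfF$. It is bounded by $C(1+\|\nabla^\ell\rho_t^\gamma\|_{L^\infty})$, and it multiplies $\nabla_v\mu$, which is already controlled. By induction on $\ell$, each weighted norm satisfies a linear Gr\"onwall inequality, and the solution is global.

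\begin{thebibliography}{99}

\bibitem{BLN79} C.~Bardos, A.-Y.~le~Roux and J.-C.~N\'ed\'elec, First order quasilinear equations with boundary conditions, \emph{Comm. Partial Differential Equations} 4 (1979), 1017--1034.

\bibitem{Bil08} P.~Biler, Radially symmetric solutions of a chemotaxis model in the plane---the supercritical case, \emph{Banach Center Publ.} 81 (2008).

\bibitem{BKLN06} P.~Biler, G.~Karch, Ph.~Lauren\c{c}ot and T.~Nadzieja, The $8\pi$-problem for radially symmetric solutions of a chemotaxis model in the plane, \emph{Math. Methods Appl. Sci.} 29 (2006), 1563--1583.

\bibitem{BDP06} A.~Blanchet, J.~Dolbeault and B.~Perthame, Two-dimensional Keller--Segel model: optimal critical mass and qualitative properties of the solutions, \emph{Electron. J. Differential Equations} (2006), No.~44.

\bibitem{Bla23} A.~Blaustein, Diffusive limit of the Vlasov--Poisson--Fokker--Planck model: quantitative and strong convergence results, \emph{SIAM J. Math. Anal.} 55 (2023).

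\bibitem{Bony87} J.-M.~Bony, Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann, en dimension 1 d'espace, \emph{Journ\'ees \'Equations aux d\'eriv\'ees partielles} (1987).

\bibitem{BC26} F.~Buseghin and C.~Collot, Classification of the dynamics of radial solutions to the 2D parabolic-elliptic Keller--Segel system, arXiv:2606.20870.

\bibitem{CM10} P.-H.~Chavanis and R.~Mannella, Self-gravitating Brownian particles in two dimensions: the case of $N=2$ particles, arXiv:0911.1022.

\bibitem{CS06} P.-H.~Chavanis and C.~Sire, Virial theorem and dynamical evolution of self-gravitating Brownian particles in an unbounded domain: II. Inertial models, arXiv:cond-mat/0504718.

\bibitem{CT22} Y.-P.~Choi and O.~Tse, Quantified overdamped limit for kinetic Vlasov--Fokker--Planck equations with singular interaction forces, \emph{J. Differential Equations} 330 (2022); arXiv:2012.00422.

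\bibitem{Deg86} P.~Degond, Global existence of smooth solutions for the Vlasov--Fokker--Planck equation in 1 and 2 space dimensions, \emph{Ann. Sci. \'Ecole Norm. Sup.} 19 (1986), 519--542.

\bibitem{DS09} J.~Dolbeault and C.~Schmeiser, The two-dimensional Keller--Segel model after blow-up, \emph{Discrete Contin. Dyn. Syst.} 25 (2009), 109--121.

\bibitem{EM10} N.~El~Ghani and N.~Masmoudi, Diffusion limit of the Vlasov--Poisson--Fokker--Planck system, \emph{Commun. Math. Sci.} 8 (2010), 463--479.

\bibitem{Gou05} T.~Goudon, Hydrodynamic limit for the Vlasov--Poisson--Fokker--Planck system: analysis of the two-dimensional case, \emph{Math. Models Methods Appl. Sci.} 15 (2005), 737--752.

\bibitem{HR18} M.~Herda and L.~M.~Rodrigues, Large-time behavior of solutions to Vlasov--Poisson--Fokker--Planck equations: from evanescent collisions to diffusive limit, \emph{J. Stat. Phys.} 170 (2018).

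\bibitem{HV96} M.~A.~Herrero and J.~J.~L.~Vel\'azquez, Singularity patterns in a chemotaxis model, \emph{Math. Ann.} 306 (1996), 583--623.

\bibitem{Hopf65} E.~Hopf, Generalized solutions of non-linear equations of first order, \emph{J. Math. Mech.} 14 (1965), 951--973.

\bibitem{JL92} W.~J\"ager and S.~Luckhaus, On explosions of solutions to a system of partial differential equations modelling chemotaxis, \emph{Trans. Amer. Math. Soc.} 329 (1992), 819--824.

\bibitem{LSV12} S.~Luckhaus, Y.~Sugiyama and J.~J.~L.~Vel\'azquez, Measure valued solutions of the 2D Keller--Segel system, \emph{Arch. Ration. Mech. Anal.} 206 (2012), 31--80.

\bibitem{Pou02} F.~Poupaud, Diagonal defect measures, adhesion dynamics and Euler equation, \emph{Methods Appl. Anal.} 9 (2002), 533--561.

\bibitem{PS00} F.~Poupaud and J.~Soler, Parabolic limit and stability of the Vlasov--Fokker--Planck system, \emph{Math. Models Methods Appl. Sci.} 10 (2000), 1027--1045.

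\bibitem{PZ04} M.~Primicerio and B.~Zaltzman, Continuation of the solution to the chemotaxis problem beyond its blow-up, in \emph{Free Boundary Problems}, Internat. Ser. Numer. Math. 147, Birkh\"auser, 2004, 255--264.

\bibitem{SC04} C.~Sire and P.-H.~Chavanis, Post-collapse dynamics of self-gravitating Brownian particles in $D$ dimensions, arXiv:cond-mat/0306406.

\bibitem{Vel04} J.~J.~L.~Vel\'azquez, Point dynamics in a singular limit of the Keller--Segel model 1: motion of the concentration regions, \emph{SIAM J. Appl. Math.} 64 (2004), 1198--1223.

\bibitem{VO90} H.~D.~Victory and B.~P.~O'Dwyer, On classical solutions of Vlasov--Poisson Fokker--Planck systems, \emph{Indiana Univ. Math. J.} 39 (1990), 105--156.

\end{thebibliography}

\end{document}
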